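# Non-uniqueness in the energy space for the Schrödinger equation posed for the Grushin Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cubic Schrödinger equation for the Grushin operator is energy-subcritical, and it is locally well-posed in $H^s_G$ for $s>\frac32$. We prove that for every $s<\frac32$, each datum in a dense subset of $H^s_G$ has a continuum of weak solutions that conserve mass and satisfy the energy inequality. This holds for both signs of the nonlinearity. The equation is ill-posed in the energy space, and the exponent $\frac32$ cannot be lowered. The proof uses an infinite chain of unstable wave packets, each triggered by a smaller one that crosses it.

## 1. Introduction

### 1.1. The Grushin–Schrödinger equation below $H^{3/2}_G$

Let $\Delta_G=\partial_x^2+x^2\partial_y^2$ on $\mathbb R^2$, $\nabla_G=(\partial_x,x\partial_y)$, and $H^s_G=(1-\Delta_G)^{-s/2}L^2$. This article concerns
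$$i\partial_tu+\Delta_Gu=F(u):=\kappa|u|^2u,\qquad\kappa=\pm1.\tag{NLS-G}$$
The case $\kappa=1$ is defocusing. The case $\kappa=-1$ is the complex conjugate of the equation of Gassot and Latocca [GL]. Smooth solutions conserve the mass and the energy $E(u)=\|\nabla_Gu\|_{L^2}^2+\frac\kappa2\|u\|_{L^4}^4$.

The scaling-critical space is $H^{1/2}_G$, as for the cubic equation on $\mathbb R^3$. The linear flow has no dispersion, however, and local well-posedness is known only for $s>\frac32$, where $H^s_G$ is an algebra. Two problems are raised in [GL, Section 1.1]: the uniqueness of weak solutions below $\frac32$, and local well-posedness between $\frac12$ and $\frac32$. We answer both negatively, including in the energy space $H^1_G$.

### 1.2. Main results

We use a restrictive notion of weak solution. Fix a smooth nondecreasing function $\mathfrak s$ on $[0,\infty)$, constant near infinity, with $\mathfrak s(r)=r$ for $r\le1$. The nonlinearity $F_R(u)=\kappa R\,\mathfrak s(|u|^2/R)u$ is globally Lipschitz, so the corresponding *truncated equation* has global solutions in $H^2_G$.

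**Definition 1.1.** An *admissible solution* on $[0,T]$ is a limit in $\mathcal C^0([0,T],L^2)$ of $H^2_G$ solutions of truncated equations with $R\to\infty$, which are bounded in $L^\infty H^1_G$ and whose data converge in $H^1_G$.

Classical $H^2_G$ solutions are admissible. Every datum in $H^1_G$ has an admissible solution (Lemma 2.2). Admissible solutions solve (NLS-G) with $F(u)\in L^\infty L^2$, conserve mass, satisfy $E(u(t))\le E(u(0))$, and attain their data strongly in $H^1_G$.

**Theorem A (Non-uniqueness for (NLS-G)).** *Let $\kappa=\pm1$ and $0\le s<\frac32$. The data in $H^1_G\cap H^s_G$ which have a continuum of admissible solutions, pairwise distinct on every interval $[0,T']$ with $T'>0$, are dense in $H^s_G$.*

Since the $\varphi\in H^\infty_G=\bigcap_jH^j_G$ with $\varphi(0,0)\neq0$ are dense, this follows from the next statement.

**Theorem A′ (Precise version).** *Let $\kappa=\pm1$, $s<\frac32$, $\varepsilon>0$, and $\varphi\in H^\infty_G$ with $\varphi(0,0)\ne0$. There are $T=T(\|\varphi\|_{H^1_G})>0$, arbitrary if $\kappa=1$, and $u_0\in\bigcap_{s'<3/2}H^{s'}_G$ with $\|u_0-\varphi\|_{H^s_G}<\varepsilon$, such that the following holds.*

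*(i) There are admissible solutions $(u^\theta)_{\theta\in[-1,1]}$ on $[0,T]$ with datum $u_0$. Any two of them differ along a sequence of times tending to $0$.*

*(ii) For each $\theta\in[-1,1]$ there are data $u^\theta_{0,j}\in H^\infty_G$, converging to $u_0$ in $H^{s'}_G$ for all $s'<\frac32$, with the following property. If $\theta\neq\theta'$, there are arbitrarily small $t>0$ such that any admissible solutions on $[0,t]$ with these data satisfy*
$$\liminf_{j\to\infty}\|u_j^\theta(t)-u_j^{\theta'}(t)\|_{L^2}>0.$$

*Remark 1.2 (Sharpness of the Cauchy theory).* Let $0\le s<\frac32$, $T>0$, and let $\mathcal O\subset H^s_G$ be open and nonempty. By (ii), no continuous map $\mathcal O\to\mathcal C^0([0,T],L^2)$ sends all smooth data to classical solutions, or even to admissible ones. For $s>\frac32$ the flow is locally Lipschitz.

*Remark 1.3 (Small data).* Since $\varphi$ can be small, non-uniqueness occurs for the defocusing equation at arbitrarily small mass and energy.

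*Remark 1.4 (Regularity of the solutions).* The solutions lie in $L^\infty H^1_G\cap\mathcal C^0L^2$. We do not prove that they conserve energy, or that they keep the regularity of $u_0$.

### 1.3. Earlier work on the Cauchy problem and on non-uniqueness

The absence of dispersion was found on the Heisenberg group in [BGX]. It prevents the flow from being smooth below the algebra exponent [GG, GL], but this does not decide continuity or uniqueness. For $1<s\le\frac32$, Gassot and Latocca [GL] solve (NLS-G) for a dense set of randomized data, with uniqueness in an affine subspace of $\mathcal C^0H^s_G$. Burq and Latocca [BL] improve the deterministic theory when $y$ has dimension at least two. Weak solutions near traveling waves on the Heisenberg group are studied in [Ga].

On Euclidean space, finite energy solutions are unique for energy-subcritical powers [Ka]; see [CHS] for the critical power. The non-uniqueness results of [Chr, Pe] concern generalized solutions far below the energy space.

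The idea that an error can travel in finite time from arbitrarily small scales to large ones goes back to Lorenz [Lo]. In fluid mechanics, non-uniqueness has been derived from instability [ABC] and from lacunary data [Pa, CP]. The closest constructions are [Coi, Cho, HQSZ], where a discrepancy is passed along a cascade of scales. Our argument shares this architecture and, like [HQSZ], tests against the backward linearized flow. We also use modulational instability [BF], the Lyapunov–Perron method, and the relative energy argument of Struwe [St].

### 1.4. Outline of the proof and main arguments

The datum is $\varphi$ plus a series of wave packets in the lowest Hermite mode, together with small corrections. Packet $n$ has frequency $k_n$ and amplitude $A_n=k_n^{o(1)}$, and travels at speed $(-1)^n$. Packet $n+1$ crosses packet $n$ at a time $t_{n+1}$, where $t_n\downarrow0$.

Each packet is modulationally unstable (Section 3). The crossing excites this instability in proportion to the mass of packet $n+1$, and we cancel the reference value of that mass by adjusting the datum. Any excess is amplified until time $t_n$. It then changes the mass of packet $n$, through an exchange with the smooth background (Section 5). After normalization, the excess mass is a number which passes almost unchanged from level $n+1$ to level $n$. It can therefore be prescribed at $n=\infty$.

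The main difficulty is that we lose control of packet $n+1$ soon after the crossing, although it continues to act on packet $n$. We use conservation laws to show that it remains a point source whose strength is Lipschitz in time (Section 6). Such a source acts on a packet moving in the opposite direction only through its mass, up to a small error (Section 4).

### 1.5. Further work

We do not decide the endpoint $s=\frac32$, uniqueness in $\mathcal C^0H^1_G$, or global regularity for smooth defocusing data. The proof uses energy-subcriticality, so it does not cover the cubic equation on the Heisenberg group.

## 2. Notation and preliminary estimates

We write $H^j=H^j_G$, $\|\cdot\|=\|\cdot\|_{L^2}$ and $\langle f_1,f_2\rangle=\int f_1\bar f_2$. Operators may be only real-linear, as is $F'(U)w=\kappa(2|U|^2w+U^2\bar w)$.

### 2.1. Hermite modes and Sobolev spaces

Let $\mathsf h_\ell$ be the Hermite functions. The modes $e^{i\eta y}|\eta|^{1/4}\mathsf h_\ell(|\eta|^{1/2}x)$ diagonalize $-\Delta_G$, with eigenvalues $(2\ell+1)|\eta|$. Set
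$$D=-i\partial_y,\qquad Z_\pm=\partial_x\pm xD,\qquad L_\pm=Z_\pm^*Z_\pm=-\Delta_G\mp D.$$
Let $\Pi_\pm$ be the orthogonal projector onto $\ker L_\pm$, which consists of the modes $\ell=0$, $\pm\eta>0$. We abbreviate $\Pi=\Pi_+$. On the range of $\Pi_\pm^\perp=1-\Pi_\pm$ we have $L_\pm\simeq-\Delta_G$.

For integer $j\geq0$, $\|f\|_{H^j}\simeq\sum_{|\alpha|\le j}\|X^\alpha f\|$, where $X^\alpha$ denotes a word in $\partial_x$ and $x\partial_y$. In particular $H^{2j}\subset H^j(\mathbb R^2)$. We use the embeddings $H^1\subset L^6$ and $H^2\subset L^\infty$ [GL, Section 2.3]. By scaling, $P_{\le\mu}=\mathbf 1_{-\Delta_G\le\mu}$ has norm $O(\mu^{3/4})$ from $L^2$ to $L^\infty$ and from $L^1$ to $L^2$. Define
$$\|f\|_{\mathcal X_\rho}=\sup_{\mu\ge\rho}\mu^{-3/4}\|P_{\le\mu}f\|,\qquad\mathcal X=\mathcal X_1=(L^2,H^{-2})_{3/4,\infty}.$$
Splitting frequencies and using Hölder's inequality gives
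$$\|f\|_{\mathcal X_\rho}\lesssim\|f\|_{L^1},\qquad\|f\|\lesssim\|f\|_{\mathcal X}^{2/5}\|f\|_{H^1}^{3/5},\qquad\|f\|_{L^4}^4\lesssim\|f\|^2+\|f\|_{H^1}^6.\tag{2.1}$$

For $j\ge2$ let
$$\|W\|_{\mathcal B^j}=\|W\|_{L^\infty}+\|\nabla_GW\|_{L^\infty}+\sum_{2\le|\alpha|\le j}\|X^\alpha W\|.$$
By the Leibniz rule, this norm controls multiplication by $W$ on $H^i$ for $|i|\le j$, and hence on $\mathcal X$. It does not increase under $W\mapsto W(\rho^{1/2}x,\rho y)$ with $\rho\le1$.

### 2.2. Local smoothing and compactness

The next two lemmas are proved in the appendix. The first is related to the anisotropic estimates of [BBG].

**Lemma 2.1 (Local smoothing).** *Let $h>0$, and let $\phi=\Pi^\perp\phi$ solve $\dot\phi+ih^{-1}L_+\phi=f$ on an interval $I\ni\tau'$. For integer $j\ge0$,*
$$\|W\phi\|_{L^2_IH^j}\lesssim h^{1/2}\big(\|W\|_{L^\infty_IH^{j+4}}+\|\dot W\|_{L^1_IH^{j+4}}\big)\big(\|\phi(\tau')\|_{H^j}+\|f\|_{L^1_IH^j}\big).$$

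**Lemma 2.2 (Admissible solutions).** *For each ball of $H^1$ there is $T>0$, arbitrary if $\kappa=1$, such that every datum in the ball has an admissible solution on $[0,T]$. If a sequence of such data converges in $H^1$, any corresponding admissible solutions have a subsequence converging in $\mathcal C^0([0,T],L^2)$ to an admissible solution. Admissible solutions have the properties listed after Definition 1.1.*

### 2.3. Parameters and rescaled variables

Fix $\varphi$ and put $b=\varphi(0,0)$. Let $g>0$ be the absolute constant defined in Section 3.1. We take a large absolute constant $\Lambda$, and then a sufficiently large integer $n_0$. For $n\ge n_0-1$ set
$$N_n=e^{n^2},\qquad A_n=e^{n^4},\qquad g\mathcal T_n=\big[(\tfrac32+\Lambda^{-2})(\Lambda-1)+1\big]\Lambda^n,\qquad t_n=\mathcal T_n/A_n^2.$$
The frequencies $k_n$ will be chosen in Section 7 so that
$$|\log k_n-\Lambda^n|\le2n^4.\tag{2.2}$$
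Put $h_n=A_n^2/k_n$ and $\delta_n=k_n^{-1/\Lambda^2}$. Packet $n$ follows the line $y=\gamma_n(t)$, where
$$\gamma_n(t)=(-1)^n(t-p_n),\qquad p_n=2(t_{n+1}-t_{n+2}+t_{n+3}-\cdots).$$
Thus $\gamma_n$ and $\gamma_{n+1}$ meet at time $t_{n+1}$.

Until Section 7 we fix $n\ge n_0$, drop this index, and write $K=k_{n-1}$. As $n\to\infty$,
$$\mathcal T=N^{o(1)},\qquad N=A^{o(1)},\qquad A=\delta^{-o(1)},\qquad K=h^{-1/\Lambda+o(1)},\qquad\delta\ge\delta_{n+1}\ge K^{-2}.$$
Positive constants $c,C$ in exponents never depend on $\Lambda$. We may therefore absorb any factor $K^C$ in a factor $h^c$. Other implicit constants may depend on $\Lambda$ and $\varphi$. We write $f_1\lessapprox f_2$ for $f_1\le A^Cf_2$.

The *variables of level $n$* are defined by
$$u(t,x,y)=A\,v\big(A^2t,\ k^{1/2}x,\ (-1)^nk(y-\gamma_n(t))\big).$$
We call them $(\tau,x,y)$, and a dot denotes $\partial_\tau$. The equation becomes
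$$i\dot v=h^{-1}L_+v+F(v),\qquad0\le\tau\le\mathcal T.\tag{2.3}$$
Packet $n+1$ now follows
$$\Gamma(\tau)=\big(0,-2(\tau-\tau_\times)/h\big),\qquad\tau_\times=A^2t_{n+1},\qquad A^{-1}\le\tau_\times=O(N^{-\infty}).$$
In the frame moving with $\Gamma$, (2.3) holds with $L_-$ in place of $L_+$.

Let $\mathcal L_U=\partial_\tau+ih^{-1}L_++iF'(U)$. If $\mathcal L_Uw=f$ and $\mathcal L_U\psi=0$, then
$$\tfrac{d}{d\tau}\operatorname{Im}\langle w,\psi\rangle=\operatorname{Im}\langle f,\psi\rangle.\tag{2.4}$$

**Definition 2.3.** A *background of level $n$* is a solution $B\in\mathcal C^0([0,t_n],H^6)$ of (NLS-G) such that, in the original variables:

- **(B1)** $\|B(t)\|\le\|\varphi\|+1$ and $\|B(t,K^{-1/2}\cdot,K^{-1}\cdot)\|_{\mathcal B^6}\le N_{n-1}A_{n-1}$;
- **(B2)** $|B(t,0,\gamma_n(t))-b|\le\varepsilon_0|b|$ for $t\le t_n-K^{-1/5}$.

Here $\varepsilon_0$ is a small absolute constant.

By (B1), $\|B\|_{H^6}\le K^C$ in the original variables. Put $\mu_0=K/k\in[h,Kh]$. Rescaling and using the equation, we obtain the following bounds in the variables of level $n$.

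- The $\mathcal B^6$ norm of $B$, and its multiplier norm on $\mathcal X_{\mu_0}$, are $O(N^{-\infty})$.
- The $\mathcal B^4$ norm of $\dot B$, its multiplier norm on $\mathcal X_{\mu_0}$, and $\|\ddot B\|_{L^\infty}$ are at most $K^C$.
- We have $\|B\|_{H^6}\le h^{-C}$ and
$$|\partial_xB|\le K^Ch^{1/2},\qquad|\partial_yB|\le K^Ch.\tag{2.5}$$

## 3. Unstable wave packets

In this section we construct an exact solution which stays close to an unstable wave on $[0,\mathcal T]$, and we bound its linearized flow.

### 3.1. Modulational instability

For $\eta\ge0$ let $e_\eta=e^{i\eta y-\eta x^2/2}$. In the Fourier variable $\eta$, the operator $\Pi$ acts as the projector $\Pi_\eta$ onto $e^{-\eta x^2/2}$ when $\eta>0$, and as $\Pi_\eta=0$ when $\eta<0$. This family is smooth away from $0$. Taking the Fourier transform in $y$, we get for Schwartz $\Phi$ and fixed $\eta\neq0$
$$\begin{gathered}\Pi\big(e^{i\eta y}\Phi(x,\tfrac yN)\big)=e^{i\eta y}(\Pi_\eta\Phi)(x,\tfrac yN)+O_{H^j}(N^{-1/2}),\\ \big\|\Pi\big(\Phi(x,\tfrac yN)\big)\big\|_{L^\infty}\lesssim N^{-1/2}.\end{gathered}\tag{3.1}$$
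The constants involve finitely many seminorms of $\Phi$. The second bound uses $\|\Pi_\eta\|_{L^1_x\to L^\infty_x}\lesssim|\eta|^{1/2}$. A Gaussian integral gives, for $\eta=\eta_1-\eta_2+\eta_3>0$,
$$\Pi_\eta(e_{\eta_1}\bar e_{\eta_2}e_{\eta_3})=\sqrt{\eta/(\eta_1+\eta_3)}\;e_\eta.\tag{3.2}$$

Fix nonzero smooth cutoffs $a_0,a,a_1$ with values in $[0,1]$, supported in $(-1,1)$, $(-2,2)$ and $(-3,3)$ respectively, with $a=1$ on $[-1,1]$ and $a_1=1$ on $[-2,2]$. They are evaluated at $y/N$. The carrier wave is
$$V=a\,e^{i\Theta}e_1,\qquad\Theta=-\kappa\omega\tau a^2,\qquad\omega=2^{-1/2}.$$
Introduce the bounded, uniformly $\frac14$-Hölder functions
$$\mathsf k(\eta,\eta')=(\eta\eta')^{1/4}\big(1+\tfrac{\eta+\eta'}2\big)^{-1/2}\mathbf 1_{\eta,\eta'>0},\qquad d(\eta)=2\mathsf k(\eta,\eta)-\omega.$$
With $d_\pm=d(1\pm\xi)$ and $\mathsf k_\xi=\mathsf k(1+\xi,1-\xi)$, set
$$\mathbb M(\xi)=-i\kappa\begin{pmatrix}d_+&\mathsf k_\xi\\-\mathsf k_\xi&-d_-\end{pmatrix},\qquad g(\xi)=\Big(\mathsf k_\xi^2-\tfrac14(d_++d_-)^2\Big)_+^{1/2}.$$
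The eigenvalues of $\mathbb M(\xi)$ have real parts $\pm g(\xi)$, so $|e^{r\mathbb M(\xi)}|\lesssim(1+|r|)e^{|r|g(\xi)}$.

The function $g(\xi)$ is even and continuous. It vanishes at $0$, and for $|\xi|\ge\xi_0$ with some $\xi_0<1$. Moreover
$$g(\tfrac45)^2=\tfrac3{10}-\Big(\sqrt{\tfrac9{14}}+\sqrt{\tfrac16}-\sqrt{\tfrac12}\Big)^2>0.04.$$
We define $g=\max_\xi g(\xi)>0$. Outside Section 3.2, $\xi\in(0,1)$ denotes a fixed maximizer.

In the basis $(e_\eta)$, the matrix $\mathbb M(\xi)$ becomes $-i\kappa M$, where
$$M=\begin{pmatrix}d_+&\sqrt{(1+\xi)/2}\\-\sqrt{(1-\xi)/2}&-d_-\end{pmatrix}.$$
Let $z$ be the eigenvalue of $M$ with $\operatorname{Im}z=-\kappa g$, and let $\mathbf r=(r_1,r_2)$ be an eigenvector. The matrix $\operatorname{diag}\big((1+\xi)^{-1/2},-(1-\xi)^{-1/2}\big)M$ is real symmetric and $z\notin\mathbb R$. Hence
$$|r_1|^2/\sqrt{1+\xi}=|r_2|^2/\sqrt{1-\xi}.\tag{3.3}$$

We perturb $V$ by $\nu\sigma$, where $\nu=N^{-2/5}$ and
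$$\begin{gathered}\sigma=a_0e^{i\Theta}\big(s_+e_{1+\xi}+s_-e_{1-\xi}+s_*e_{2+\xi}\big),\\(s_+,\bar s_-)=e^{-i\kappa z\tau}\mathbf r,\qquad s_*=s_0e^{-i\kappa d(2+\xi)\tau}.\end{gathered}$$
The number $s_0$ has modulus one and is chosen in Section 5. The pair $s_\pm$ decays like $e^{-g\tau}$; the crossing will convert part of it into a growing pair. The third wave couples the growing pair to the background. By (3.1) and (3.2),
$$i\dot V-\Pi F(V)\quad\text{and}\quad i\dot\sigma-\Pi F'(V)\sigma\quad\text{are }O_{H^6}(\mathcal T^CN^{-1/2}).\tag{3.4}$$

### 3.2. Linear estimates

Define $\mathcal E$ on $L^2(\mathbb R)$ by $\widehat{\mathcal Ef}(x,\eta)=(\eta/\pi)^{1/4}e^{-\eta x^2/2}\hat f(\eta)\mathbf 1_{\eta>0}$. Then $\mathcal E\mathcal E^*=\Pi$, and $\mathcal E$ and $\mathcal E^*$ are bounded between $H^{j/2}(\mathbb R)$ and $H^j$. Fix $\vartheta\in\mathcal C_c^\infty(0,\infty)$ equal to $1$ near $[1-\xi_0,3]$.

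**Proposition 3.1.** *(i) Suppose that multiplication by $U-V$ has norm at most $N^{-1/4}$ on $H^j$, for $0\le j\le6$ and $\tau\in[0,\mathcal T]$. Then the propagator of $\mathcal L_U$ from $\tau'$ to $\tau$ has norm at most $\mathcal T^Ce^{g|\tau-\tau'|}$ on $H^j$ for $|j|\le6$, and on $\mathcal X$.*

*(ii) The operator $\mathcal L_V$ has a right inverse $f\mapsto w$, from $L^1H^6$ to $\mathcal C^0H^6$, of norm at most $\mathcal T^C$. It satisfies $w(0)=\mathcal E\vartheta(D)f_0$, where $f_0$ is supported in $[-3N,3N]$ and $\|f_0\|\le\mathcal T^C\|f\|_{L^1H^6}$.*

*Proof. Step 1: reduction to a multiplier.* We have $\mathcal E^*e^{-x^2}e^{i\rho y}\mathcal E=e^{i\rho y}\mathsf k(D+\rho,D)$, and a similar formula for the conjugate term. Write the slowly varying factors as Fourier integrals and use the Hölder continuity of $\mathsf k$. On $H^{j/2}(\mathbb R)$ this gives
$$(\partial_\tau+i\mathcal E^*F'(V)\mathcal E)\,e^{i\Theta}=e^{i\Theta}(\partial_\tau-a^2\mathbb M)+O(\mathcal T^CN^{-1/4}),$$
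where $\mathbb Mf=-i\kappa\big(d(D)f+\mathsf k(D,2-D)(e^{2iy}\bar f)\big)$. On the pair $(e^{-iy}f,e^{iy}\bar f)$, this operator is the Fourier multiplier $\mathbb M(\xi)$.

*Step 2: two symbols.* Let $\pi_u(\xi)$ be the spectral projector on the growing eigenvector when $g(\xi)>1/\mathcal T$, and zero otherwise. Then $|\pi_u|\lesssim\mathcal T$. For $|r|\le\mathcal T$ consider
$$p_1(r)=\mathbf 1_{r>0}\,e^{ra^2\mathbb M(\xi)},\qquad p_2(r)=e^{ra^2\mathbb M(\xi)}\big(\mathbf 1_{r>0}-a_1\pi_u(\xi)\big).$$
Both solve $\partial_rp=a^2\mathbb Mp$ for $r\neq0$ and jump by the identity at $r=0$. Together with any fixed number of derivatives in $y/N$, they are bounded by $\mathcal T^Ce^{gr}$ and $\mathcal T^C$ respectively. They do not depend on $y$ for $|y|\ge3N$.

Let $\operatorname{Op}(p)$ be the left quantization. It preserves conjugate pairs, so it acts on $f$. Expand $p$, minus its value for large $|y|$, as a Fourier integral in $y/N$. This shows that $\operatorname{Op}(p)$ obeys the same bounds on $H^{j/2}(\mathbb R)$, and that $\mathbb M\operatorname{Op}(p)-\operatorname{Op}(\mathbb Mp)$ obeys them with an extra factor $N^{-1/4}$. No regularity of $p$ in $\xi$ is needed.

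*Step 3: inversion.* Given $f$, set
$$\begin{aligned}w_1&=\mathcal Ee^{i\Theta}\int_0^{\mathcal T}\operatorname{Op}(p(\tau-\tau'))\,(e^{-i\Theta}\mathcal E^*f)(\tau')\,d\tau',\\ w_2&=\int_0^\tau e^{-i(\tau-\tau')L_+/h}\,\Pi^\perp\big(f-iF'(V)w_1\big)\,d\tau'.\end{aligned}$$
Then $\mathcal L_U(w_1+w_2)-f$ is the sum of the errors of Steps 1 and 2, of $iF'(V)w_2$, and of $i(F'(U)-F'(V))(w_1+w_2)$. We estimate $F'(V)w_2$ by Lemma 2.1 on unit time intervals.

For $p=p_1$, the error operator has norm at most $\mathcal T^CN^{-1/4}$ on $L^1(e^{-g\tau}d\tau;H^j)$, and $w_1(0)=w_2(0)=0$. A Neumann series bounds the Duhamel operator of $\mathcal L_U$. Subtracting a free solution then bounds the propagator. The same argument applies from any initial time and in both directions. Negative $j$ follow from (2.4), and $\mathcal X$ follows by interpolation. This proves (i).

For $p=p_2$ and $U=V$ we argue in $L^1H^6$, without weight. Here $w_1(0)=\mathcal Ef_0$ with $f_0$ supported in $[-3N,3N]$. Since $\pi_u$ vanishes for $|\xi|\ge\xi_0$, the function $\mathcal E(1-\vartheta(D))f_0$ is $O_{H^6}(\mathcal T^CN^{-1}\|f\|_{L^1H^6})$. We subtract it from $w_1$ before summing the Neumann series. ∎

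### 3.3. Construction of a packet

**Proposition 3.2.** *For every background $B$ there is a solution $U=B+Q\in\mathcal C^0([0,\mathcal T],H^6)$ of (2.3), depending continuously on $B$, such that*
$$\|Q-V-\nu\sigma\|_{L^\infty H^6}\le\mathcal T^C\nu^2N^{1/2}=\mathcal T^CN^{-3/10}.\tag{3.5}$$
*The function $q=Q(0)$ satisfies $\Pi q=q$, has $y$-frequencies in $\operatorname{supp}\vartheta$, and obeys $\|(1+x^2+y^2)^jq\|_{H^1}\le N^{C_j}$ for each fixed $j$.*

*Proof.* Let $Q_1=\vartheta(D)\Pi(V+\nu\sigma)$. By (3.1), $Q_1-V-\nu\sigma$ and its time derivative are $O_{H^6}(\mathcal T^CN^{-1/2})$. Let
$$Q_2=-i\int_0^\tau e^{-i(\tau-\tau')L_+/h}\,\Pi^\perp F(Q_1)\,d\tau'.$$
Both $F(Q_1)$ and its time derivative are $\lessapprox1$ in $L^1\cap H^6$. We use the $L^1$ bound on the range of $P_{\le\mu}$ and integrate by parts in time on the complement. With $\mu=h^{4/7}$ this gives $\|Q_2\|_{H^6}\lessapprox\mu^{3/4}+h/\mu\lesssim h^{3/7}$.

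By (3.4) and the bounds on $B$, the function $U_1=B+Q_1+Q_2$ has residual
$$\rho=\dot U_1+ih^{-1}L_+U_1+iF(U_1)=O_{H^6}(\mathcal T^C\nu^2N^{1/2}).$$
It remains to solve
$$\mathcal L_Vr=-\rho-i\big(F(U_1+r)-F(U_1)-F'(V)r\big).$$
On a ball of radius $\mathcal T^CN^{-3/10}$ in $\mathcal C^0H^6$, the right side has Lipschitz constant at most $N^{-1/4}$. Proposition 3.1 (ii) gives a contraction, which depends continuously on $B$. The properties of $q$ hold because $\vartheta(D)\Pi$ and $\mathcal E\vartheta(D)$ have Schwartz kernels, of convolution type in $y$. ∎

We call $Q$ a *packet of level $n$*. By (3.5), Proposition 3.1 (i) applies to $U$. Also $\|U\|_{L^\infty}\lesssim1$ and $\|Q\|_{H^6}+\|U\|_{\mathcal B^6}\lesssim N^{1/2}$.

## 4. Action of a moving point source

### 4.1. Slow variation and localization

We treat two cases together.

- $\phi=Q$ on $[0,\mathcal T]$, with weight $\Omega=1$.
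- $\phi=\psi$ on $[0,\tau_1]\subset[0,\mathcal T]$, where $\mathcal L_U\psi=0$ and $\|\psi(\tau_1)\|_{H^6}\le1$, with weight $\Omega(\tau)=e^{g(\tau_1-\tau)}+h^{-10}$.

Let $\mathcal D=\{|x|\le h^{-3/8},\ |y|\le h^{-3/4}\}$.

**Lemma 4.1.** *In both cases,*
$$\|\phi\|_{H^6}+\|\dot\phi\|_{H^4}+\|\phi\|_{\mathcal X_{\mu_0}}\le K^C\Omega,\tag{4.1}$$
$$\|\Pi^\perp\phi\|_{H^1}+\|\phi\|_{L^2(\mathbb R^2\setminus\mathcal D)}\le K^Ch^{1/12}\Omega(0).\tag{4.2}$$
*Moreover,*
$$\|\dot\psi\|_{\mathcal X_{\mu_0}}+\|F'(U)\psi\|_{\mathcal X_{\mu_0}}+h^{1/2}\|\ddot\psi\|\le K^C\Omega.\tag{4.3}$$

*Proof. Step 1: time derivatives.* The $H^6$ bounds are known. If $\mathcal L_Uw=f$ on an interval $I\ni\tau'$, then for $0\le j\le4$
$$\|\Pi^\perp w\|_{L^\infty_IH^j}\lesssim\|w(\tau')\|_{H^j}+\|\Pi w\|_{L^1_IH^j}+\|f\|_{L^1_IH^j}.\tag{4.4}$$
Indeed, in the equation for $\Pi^\perp w$, the source $F'(V)\Pi^\perp w$ is absorbed by Lemma 2.1. The source $(F'(U)-F'(V))\Pi^\perp w$ is absorbed because $\mathcal TN^{-1/4}\ll1$.

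Apply (4.4) to $w=\dot Q$, with $\tau'=0$. The source is $-i(F'(U)-F'(B))\dot B$. Both $\Pi\dot Q=-i\Pi(F(U)-F(B))$ and $\dot Q(0)$ are $\lessapprox1$ in $H^4$, the latter because $L_+q=0$. This bounds $\dot Q$.

Next apply (4.4) to $\dot\psi$ on $[\tau,\tau_1]$, with $\tau'=\tau_1$. The source is $-iF''(U)(\dot U,\psi)$, the terminal value is $O(h^{-1})$, and $\Pi\dot\psi=-i\Pi F'(U)\psi$. This bounds $\dot\psi$.

For $\ddot\psi$, with $j=0$, all terms are $O(K^C\Omega)$ except a source bounded by $h^{-1}|\psi||L_+\dot Q|$, which comes from $\ddot Q$. The function $L_+\dot Q$ lies in the range of $\Pi^\perp$ and solves the free equation with data and source $O_{L^2}(K^C)$. Lemma 2.1 with $W=\psi$ bounds this term by $K^Ch^{-1/2}\Omega$.

*Step 2: low frequencies.* In both cases
$$i\dot\phi=h^{-1}L_+\phi+F'(B)\phi+O(|Q||\phi|).$$
The last term is $O_{L^1}(K^C\Omega)$, and $F'(B)$ is $O(N^{-\infty})$ on $\mathcal X_{\mu_0}$. Also $\|q\|_{\mathcal X_{\mu_0}}\lesssim\|q\|$ and $\|\psi(\tau_1)\|_{\mathcal X_{\mu_0}}\le h^{-1}$. Gronwall's lemma gives the bounds for $\phi$ and $F'(U)\psi$. The same argument applies to $\dot\psi$, whose additional source $F''(B)(\dot B,\psi)$ is now controlled in $\mathcal X_{\mu_0}$.

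*Step 3: localization.* By Step 1, $\|L_+\phi\|\le K^Ch\Omega$. Splitting frequencies at $h^{4/7}$ and using Step 2, we get
$$\|\Pi^\perp\phi\|\le K^Ch^{3/7}\Omega,\qquad\|Z_+\phi\|\le K^Ch^{5/7}\Omega.$$
Let $\chi$ vanish on $\frac12\mathcal D$ and equal $1$ outside $\mathcal D$, with $|\nabla_G\chi|\lesssim h^{3/8}$. On its support $|U|+|B|\lesssim N^{-1/4}$, so
$$\Big|\tfrac d{d\tau}\|\chi\phi\|^2\Big|\lesssim h^{-5/8}\|Z_+\phi\|\,\|\chi\phi\|+N^{-1/2}\|\chi\phi\|^2.$$
We integrate from $0$ for $Q$, and from $\tau_1$ for $\psi$. Since $\frac57-\frac58>\frac1{12}$, (4.2) follows. ∎

Let $\chi_1$ be a rescaled cutoff which vanishes on $\mathcal D$ and equals $1$ outside $2\mathcal D$. Interpolating (4.2) with the $H^6$ bound gives
$$\|\chi_1Q\|_{H^2}\le h^c.\tag{4.5}$$

### 4.2. Only the mass is detected

Define $\tau_a$ by $e^{g\tau_a}=h^{-10}$. Let $\zeta$ be the solution of
$$\mathcal L_U\zeta=0,\qquad\zeta(\tau_\times)=-i\kappa\pi^{-1/2}h\sqrt D\,\Pi Q(\tau_\times).$$
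Then $\|\zeta(\tau)\|_{H^5}\lessapprox he^{g\tau}$, and $\operatorname{Im}\langle\zeta,\psi\rangle$ does not depend on time.

**Proposition 4.2.** *Let $\psi$ be as above, with $\tau_1\ge2\tau_a$. Let $S$ be complex and $m$ real on $[0,\tau_a]$, both Lipschitz, with $|S|+|\dot S|+|m|+|\dot m|\le K^Ce^{4g\tau/5}$. Then*
$$\int_0^{\tau_a}\operatorname{Re}\big[(S+2\kappa mQ)\bar\psi\big](\tau,\Gamma(\tau))\,d\tau=-m(\tau_\times)\operatorname{Im}\langle\zeta,\psi\rangle+O(h^{1+c}e^{g\tau_1}).$$

*Proof.* Put $\Psi=e^{-g(\tau_1-\tau)}\psi$, $\tilde S=e^{-g\tau}S$ and $\tilde m=e^{-g\tau}m$. On $[0,\tau_a]$, the function $\Psi$ satisfies (4.1) and (4.3) with $\Omega=1$. It also satisfies (4.2) with $\Omega=1$ when $\tau\le1$. It solves
$$i\dot\Psi=h^{-1}L_+\Psi+f,\qquad f=F'(U)\Psi+ig\Psi.$$
The one-dimensional Sobolev inequalities in $x$ and in $\tau$ give, for any function $w$,
$$\int\sup_{\tau\le\tau_a}|w(\tau,0,y)|^2dy\lesssim\mathcal T\|w\|_{L^\infty H^1}\big(\|w\|_{L^\infty H^1}+\|\dot w\|_{L^\infty H^1}\big).\tag{4.6}$$
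Along $\Gamma$ we have $d\tau=\frac h2|dy|$.

*Step 1: the term with $m$.* By (4.5) and (4.6), the region $|y|\ge2h^{-3/4}$ contributes $O(h^{1+c})$ to $\int\tilde mQ\bar\Psi\,d\tau$. In the remaining region $|\tau-\tau_\times|\le h^{1/4}$. By (4.1), freezing the time at $\tau_\times$ costs $K^Ch^{5/4}$. By (4.2) and (4.5), we may then integrate over all $y$ and replace $Q,\Psi$ by $\Pi Q,\Pi\Psi$. The identity
$$\int(\Pi Q\,\overline{\Pi\Psi})(0,y)\,dy=\pi^{-1/2}\langle\sqrt D\,\Pi Q,\Psi\rangle$$
gives the main term.

*Step 2: integration by parts in the term with $S$.* We must show that $\int\overline{\tilde S}\,\Psi(\tau,\Gamma(\tau))d\tau=O(h^{1+c})$. The part $P_{\le\mu_0}\Psi$ is $O_{L^\infty}(K^Ch^{3/2})$. Let $\partial_\Gamma$ denote the time derivative in the frame of $\Gamma$, and put
$$J=P_{>\mu_0}\big(L_-^{-1}\Pi_-^\perp+L_+^{-1}\Pi_-\big).$$
Writing the equation in both frames, we obtain
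$$P_{>\mu_0}\Psi=hJ\big(i\partial_\Gamma\Pi_-^\perp\Psi+i\Pi_-\dot\Psi-f\big).$$
We integrate the first term by parts along $\Gamma$. The boundary term at $\tau_a$ is negligible, because $|\tilde S(\tau_a)|\le K^Ch^2$. It remains to bound by $K^Ch^c$:

- (a) the $L^1_\tau$ norms along $\Gamma$ of $J\Pi_-^\perp\Psi$, $Jf$ and $J\Pi_-\dot\Psi$;
- (b) the value of $J\Pi_-^\perp\Psi(0)$ at $\Gamma(0)$.

*Step 3: proof of (a) and (b).* Let $\mu$ be a small positive power of $h$. By the $\mathcal X_{\mu_0}$ bounds, a dyadic block of frequency $\mu'\in[\mu_0,\mu]$ contributes at most $K^C\mu'^{\,1/2}$ in $L^\infty$. These blocks sum to $K^C\mu^{1/2}$.

The operator $P_{>\mu}J$ maps $L^2$ to $H^2$ with norm $O(\mu^{-1})$. By (4.6), the high frequencies of the first two functions in (a) contribute $K^C\mu^{-1}h^{1/2}$. For the third function we use
$$L_+\Pi_-\dot\Psi=h\,\Pi_-(i\ddot\Psi-\dot f)$$
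and (4.3), which give the $L^\infty$ bound $K^C\mu^{-2}h^{1/2}$.

In (b), the high frequencies of $\Pi^\perp\Psi$ contribute $K^C\mu^{-1}h^{1/12}$. On the range of $\Pi$ we have $L_-=2D$. There we insert a smooth cutoff to $\mu\lesssim D\lesssim\mu^{-1}$, at a cost $K^C\mu^{1/2}$. The kernel of the resulting operator at the point $\Gamma(0)$, multiplied by $1+|y-y'|$, has $L^2$ norm at most $\mu^{-C}$. Since $\Gamma(0)$ is at distance at least $h^{-1/2}$ from $\mathcal D$, (4.2) gives the bound $K^C\mu^{-C}h^{1/12}$. We conclude by taking $\mu=h^{c'}$ with $c'>0$ small. ∎

## 5. Amplification and exchange of mass

The first-order effect of $\zeta$ on the final mass of the packet is
$$G=2\operatorname{Re}\langle\zeta(\mathcal T),Q(\mathcal T)\rangle.$$

**Proposition 5.1.** *One can choose $s_0$, depending only on $n$ and $b$, so that $G\simeq h\nu^2Ne^{g\mathcal T}/A$ for every background $B$.*

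*Proof.* Write $\mathfrak a=e^{g\mathcal T}/A$.

*Step 1: a backward problem.* Gauge invariance gives $\mathcal L_U(iU)=\mathcal L_B(iB)=0$. Hence
$$\mathcal L_U(iQ)=f:=-i\big(F'(U)-F'(B)\big)(iB).$$
Let $\beta(\tau)=iB(\tau,0,0)$. By (B1) and (B2), $\|\beta\|_{L^1_\tau}\lesssim\mathcal T/A$. By (2.5) and (4.2),
$$if=F'(Q)\beta+O_{L^1L^2}(N^{-\infty}/A),\qquad\|f\|_{L^1L^2}\le N/A.$$
Solve $\mathcal L_U\phi=f$ with $\phi(\mathcal T)=0$, and set $\psi=iQ-\phi$. Then $\mathcal L_U\psi=0$ and $\|\phi\|+\|\psi\|\le N^2\mathfrak a$.

Applied to $(\zeta,\psi)$, identity (2.4) gives $G=-2\kappa\pi^{-1/2}h\operatorname{Re}\langle\sqrt D\,\Pi Q,\phi\rangle(\tau_\times)$. Applied to $(iQ,\psi)$, it gives $|\operatorname{Re}\langle Q,\phi\rangle|\le\mathfrak a$. With (4.2) we obtain
$$G=-2\kappa\pi^{-1/2}h\operatorname{Re}\big\langle(\sqrt D-1)\Pi Q,\phi\big\rangle(\tau_\times)+O(h\mathfrak a).\tag{5.1}$$

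*Step 2: approximation of $\phi$.* Let $\tilde\beta=e^{-i\Theta}\beta$ and
$$\phi^{\rm app}=e^{i\Theta}\Big(\phi_2e_2+\nu a_0\big(\phi_+e_{1+\xi}+\phi_-e_{1-\xi}+\phi_3e_{3+\xi}\big)\Big).$$
The coefficients vanish at $\mathcal T$. We determine them by applying (3.2) to $F'(V+\nu\sigma)(\beta e_0+\phi^{\rm app})$, to first order in $\nu$, keeping only the wave $s_*$ in $\sigma$. With $\Phi=(\phi_+,\bar\phi_-)$, the equations are
$$i\kappa\dot\phi_2=a^2\big(d(2)\phi_2+\overline{\tilde\beta}\big),\tag{5.2}$$
$$i\kappa\dot\Phi=M\Phi+2s_*\begin{pmatrix}\sqrt{\frac{1+\xi}{2+\xi}}\,\tilde\beta+\sqrt{\frac{1+\xi}{3+\xi}}\,\bar\phi_2\\[4pt]-\sqrt{\frac{1-\xi}3}\,\bar\phi_2\end{pmatrix}.\tag{5.3}$$
Similarly, $i\kappa\dot\phi_3-d(3+\xi)\phi_3$ is a fixed linear combination of $s_*\phi_2$ and $s_*\overline{\tilde\beta}$. The equations for $\Phi$ and $\phi_3$ are taken on the support of $a_0$, where $a=1$. We have $|\phi_2|+|\phi_3|\le\mathcal T^C/A$ and $|\Phi|\le\mathcal T^Ce^{-g\tau}\mathfrak a$.

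Call a source *negligible* if its norm in $L^1(e^{g\tau}d\tau;L^2)$ is at most $\mathcal T^C\mathfrak a$. By Proposition 3.1, its backward response at $\tau_\times$ is $O_{L^2}(\mathcal T^C\mathfrak a)$. In $\mathcal L_U\Pi\phi^{\rm app}-f$, the following terms are negligible:

- the errors from (3.1) and (3.5), and the terms with an additional factor $B$;
- the terms of order $\nu^2$ or higher, because $\nu^2N^{1/2}\le1$;
- the terms of order $\nu$ containing $s_\pm$, because $|s_\pm|\lesssim e^{-g\tau}$.

Two sources remain, and we remove them by free Duhamel integrals from $\mathcal T$.

The first lies in the range of $\Pi^\perp$ and has weighted norm at most $N\mathfrak a$. Call its integral $\phi^\perp$. Then $F'(U)\phi^\perp$ is negligible, by the smallness of $B$ and by Lemma 2.1 with $W=Q$ on unit intervals.

The second is the projection by $\Pi$ of the terms of frequency zero, which come from $|V|^2\beta$ and $V^2\bar e_2$. By (3.1), its integral $\phi^0$ satisfies $\|\phi^0\|_{L^\infty}\le\mathcal T^CN^{-1/2}/A$ and $\|\phi^0\|\le N/A$. So $F'(U)\phi^0$ is negligible too.

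Since $\tau_\times=O(N^{-\infty})$ and $N\le e^{g\mathcal T}$, we conclude that
$$\Pi\phi(\tau_\times)=\nu a_0\big(\phi_+(0)e_{1+\xi}+\phi_-(0)e_{1-\xi}\big)+O_{L^2}(\mathcal T^C\mathfrak a).\tag{5.4}$$

*Step 3: the coupling does not vanish.* Only the eigenvector $\mathbf r$ grows backward in time. Thus $\Phi(0)=\Upsilon\mathbf r+O(\mathcal T^C/A)$, where $\Upsilon=\mathbf l\cdot\Phi(0)/(\mathbf l\cdot\mathbf r)$ and
$$\mathbf l=\Big(1,\ (d_+-z)\sqrt{2/(1-\xi)}\Big)$$
is a left eigenvector for $z$. Let $z'=z-d(2+\xi)$ and $I=\int_0^{\mathcal T}e^{i\kappa z'\tau}\tilde\beta\,d\tau$. Integration by parts in (5.2) gives
$$\int_0^{\mathcal T}e^{i\kappa z'\tau}\bar\phi_2\,d\tau=-\frac I{z'+d(2)}+O(\mathcal T^C/A).$$
Integrating (5.3) against $\mathbf l$, we find
$$\mathbf l\cdot\Phi(0)=\frac{2i\kappa s_0\,\mathfrak c\,I}{z'+d(2)}+O(\mathcal T^C/A),$$
where
$$\mathfrak c=\sqrt{\tfrac{1+\xi}{2+\xi}}\,\big(z'+d(2)\big)-\sqrt{\tfrac{1+\xi}{3+\xi}}-\sqrt{\tfrac23}\,(z-d_+).$$
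Because $\xi<1$,
$$\operatorname{Im}\mathfrak c=\Big(\sqrt{\tfrac{1+\xi}{2+\xi}}-\sqrt{\tfrac23}\Big)\operatorname{Im}z\ne0.$$
The time interval excluded in (B2) has length $A^2K^{-1/5}$ in $\tau$, so
$$I=(1+O(\varepsilon_0))\,\frac bA\,\frac{e^{i\kappa(z'+\omega)\mathcal T}}{\kappa(z'+\omega)}.$$
As $|e^{i\kappa z'\mathcal T}|=e^{g\mathcal T}$, we can choose $s_0$ independently of $B$ so that $\kappa\operatorname{Re}\Upsilon\simeq\mathfrak a$.

*Step 4: conclusion.* By (3.5),
$$\begin{aligned}(\sqrt D-1)\Pi Q(\tau_\times)={}&\nu a_0\Big((\sqrt{1+\xi}-1)r_1e_{1+\xi}+(\sqrt{1-\xi}-1)\bar r_2e_{1-\xi}\Big)\\&+O_{L^2}(\mathcal T^C\nu^2N^{1/2}).\end{aligned}$$
Insert this and (5.4) into (5.1). Using $\int|e_\eta|^2dx=\sqrt{\pi/\eta}$ and (3.3), we get, with a constant $C_0>0$,
$$G=C_0\,h\nu^2N\Big(\big(2-\sqrt{1+\xi}-\sqrt{1-\xi}\big)\,\kappa\operatorname{Re}\Upsilon+O(\mathcal T^CN^{-1/10}\mathfrak a)\Big).$$
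The factor $2-\sqrt{1+\xi}-\sqrt{1-\xi}$ is positive. ∎

## 6. The crossing of two packets

Passing from the variables of level $n+1$ to those of level $n$ multiplies the mass by
$$\lambda=(A_{n+1}/A_n)^2(k_n/k_{n+1})^{3/2}=h^{\frac32(\Lambda-1)+o(1)}.$$
For large $\Lambda$, factors $h^{-C}$ can therefore be absorbed in $\lambda^c$. In this section we assume that
$$G\lambda\delta_{n+1}=\delta.\tag{6.1}$$
Let $\zeta_0=P_{\le1/h}\zeta(0)\in H^\infty$. Then $\|\zeta_0\|_{H^6}\le1$ and $\|\zeta_0-\zeta(0)\|\le h^2$.

**Proposition 6.1.** *Let $v$ be an admissible solution on $[0,\mathcal T]$, written in the variables of level $n$, and let $w=v-U$. Assume that*
$$w(0)=\alpha\zeta_0+\tilde q+r,\qquad\alpha\in\mathbb R,\quad|\alpha|\le\lambda N_{n+1}^2,\quad\|r\|_{H^1}\le\lambda^2,$$
*where $\tilde q$ is either zero or the initial value of a packet of level $n+1$.*

*(i) We have $\|w(\tau_\times)\|^2\lessapprox\lambda$. If $\tilde q=0$, then $\|w(\tau_\times)\|^2\lessapprox\lambda^2$.*

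*(ii) If $\mathsf m:=\alpha+\|w(\tau_\times)\|^2$ satisfies $|\mathsf m|\le3\lambda\delta_{n+1}$, then*
$$\|v(\mathcal T)-B(\mathcal T)\|^2=\|Q(\mathcal T)\|^2+G\mathsf m+O(\delta^{4/3}).$$

The proof occupies the rest of the section. The frequencies of $\tilde q$ are of size $\lambda^{-2/3}$ up to powers of $A$, and $Z_-\tilde q=0$. Hence
$$\begin{gathered}\|w(0)\|_{\mathcal X}+\|Z_-w(0)\|\lessapprox\lambda,\qquad\|w(0)\|_{H^1}^2\lessapprox\lambda^{1/3},\\ \|w(0)-\alpha\zeta(0)\|_{H^{-6}}\lessapprox\lambda h^2.\end{gathered}\tag{6.2}$$
The equation for $w$ is
$$\mathcal L_Uw=-i\mathcal R,\qquad\mathcal R=\kappa\big(2U|w|^2+\bar Uw^2+|w|^2w\big).$$
The function $\varrho(\tau)=\sup_{[0,\tau]}(\|w\|^2+\|w\|_{L^4}^4)$ is continuous, and $\|\mathcal R\|_{L^1}\lesssim\varrho$. We work on the largest interval $[0,\tau^*]\subset[0,\mathcal T]$ on which $\varrho\le\delta$.

### 6.1. Step 1: relative energies and rough bounds

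We first prove
$$\|Z_\pm w(\tau)\|^2\lessapprox\|Z_\pm w(0)\|^2+\varrho(\tau).\tag{6.3}$$
The approximating solutions converge in $\mathcal C^0(L^2\cap L^4)$, so it suffices to prove this for them, uniformly in $R$. For large $R$, the function $U$ also solves the truncated equation.

Write $F_R(v)=\mathcal G'(|v|^2)v$ with $\mathcal G(0)=0$. Conservation of energy and momentum shows that $E_\pm(v)=\|Z_\pm v\|^2+h\int\mathcal G(|v|^2)$ is constant. Taylor's formula gives
$$E_\pm(v)-E_\pm(U)=2\operatorname{Re}\langle L_\pm U+hF(U),w\rangle+\|Z_\pm w\|^2+O(h\varrho).$$
The functions $-i(L_\pm U+hF(U))$ equal $h\dot U$ and $h\dot U-2\partial_yU$. They solve the linearized equation and are $\lessapprox1$ in $L^\infty$. By (2.4), the time derivative of the linear term is $\lessapprox\varrho$. This proves (6.3).

In particular $\|w\|_{H^1}^2\lessapprox\lambda^{1/3}+\varrho$. Let $\mathsf X(\tau)=\sup_{[0,\tau]}\|w\|_{\mathcal X}$. By (2.1),
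$$\varrho\lessapprox\mathsf X^{4/5}(\lambda^{1/3}+\varrho)^{3/5}+(\lambda^{1/3}+\varrho)^3,\tag{6.4}$$
and hence $\varrho\lessapprox\lambda+\lambda^{1/5}\mathsf X^{4/5}+\mathsf X^2$. Set $\mathsf Y=\lambda^{-1}\sup_{[0,\tau^*]}e^{-g\tau}\mathsf X$. Duhamel's formula in $\mathcal X$ and Proposition 3.1 give
$$\mathsf Y\lessapprox1+\mathsf Y^{4/5}+\delta^{1/2}\mathsf Y.$$
Thus $\mathsf Y\lessapprox1$, and
$$\|w\|_{\mathcal X}\lessapprox\lambda e^{g\tau},\qquad\varrho+\|w\|_{H^1}^6\lessapprox\lambda e^{4g\tau/5}+\lambda^2e^{2g\tau}.\tag{6.5}$$
It follows that $\tau^*>2\tau_a$, and the first part of (i) holds. If $\tilde q=0$, then $\lambda^{1/3}$ can be replaced by $\lambda^2$ in (6.4), which gives the second part.

### 6.2. Step 2: reduction to a point source

Let $\tau\le\tau_a$. By (6.3) and (6.5), $\|w\|_{\mathcal X}+\|Z_-w\|^2+\varrho\le h^{-C}\lambda$. Splitting frequencies at $\lambda^{-2/5}$ gives
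$$\|\Pi_-^\perp w\|\le h^{-C}\lambda^{7/10}.\tag{6.6}$$
Let $\chi$ be a radial cutoff about $\Gamma(\tau)$, equal to $0$ within distance $h^2$ and to $1$ beyond distance $2h^2$. We claim that
$$\|\chi w\|^2\le h^{-C}\lambda^{6/5}.\tag{6.7}$$

Again it suffices to treat the approximating solutions, which eventually satisfy the bounds above. Work in the frame of $\Gamma$ and put $\mathcal A=\chi D\chi$. The local momentum identity is
$$\tfrac d{d\tau}\langle\mathcal Av,v\rangle=\tfrac2h\operatorname{Im}\big\langle Z_-v,[Z_-,\mathcal A]v\big\rangle+\int\partial_y(\chi^2)\big(|v|^2\mathcal G'(|v|^2)-\mathcal G(|v|^2)\big).$$
The commutator $[Z_-,\chi]$ is compactly supported and divisible by $x$. Hence $\|[Z_-,\mathcal A]f\|\le h^{-C}\|f\|_{H^1}$.

Subtract the same identity for $U$ and integrate in time. On both sides, the terms linear in $w$ are pairings with functions of $H^2$ norm at most $h^{-C}$. They are therefore bounded by $h^{-C}\|w\|_{\mathcal X}$. The other terms on the right are bounded by
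$$h^{-C}\big(\|Z_-w\|\|w\|_{H^1}+\varrho\big)\le h^{-C}\lambda^{2/3}.$$
The decay in Proposition 3.2 gives $\|\chi w(0)\|_{H^1}\le h^{-C}\lambda$. Since
$$\|\nabla_G(\chi w)\|^2=\|Z_-(\chi w)\|^2-\langle\mathcal Aw,w\rangle,$$
we obtain $\|\chi w\|_{H^1}^2\le h^{-C}\lambda^{2/3}$. Also $\|\chi w\|_{\mathcal X}\le h^{-C}\lambda$, so (2.1) yields (6.7).

Now define
$$m=\|w\|^2,\qquad S=\int F(\Pi_-w)+2\kappa m\,B(\tau,\Gamma(\tau)).$$
The equation gives $|\dot m|\lesssim\varrho$. In the frame of $\Gamma$, the time derivative of $\Pi_-w$ is $-i\Pi_-(F(v)-F(U))$. Hence, by (2.1),
$$\Big|\tfrac d{d\tau}\int F(\Pi_-w)\Big|\lesssim\|\Pi_-w\|_{L^4}^2\big(\|w\|+\|w\|_{H^1}^3\big)\lesssim\|w\|^2+\|w\|_{H^1}^6.$$
By (2.5) and (6.5), the functions $S/\lambda$ and $m/\lambda$ satisfy the hypothesis of Proposition 4.2.

Let $\psi$ be as in that proposition. By (6.7), $\mathcal R$ has $L^1$ norm at most $h^{-C}\lambda^{11/10}$ outside the disc of radius $2h^2$ about $\Gamma(\tau)$. Inside the disc, we replace the Lipschitz functions $U$ and $\psi$ by their values at $\Gamma(\tau)$. By (6.6), we may replace $w$ by $\Pi_-w$ in $\int F(w)$ and in $\int w^2$. Finally $\int(\Pi_-w)^2=0$, because all the frequencies of $\Pi_-w$ are negative. Consequently
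$$\Big|\langle\mathcal R,\psi\rangle-\big[(S+2\kappa mQ)\bar\psi\big](\tau,\Gamma(\tau))\Big|\lessapprox\lambda h^2e^{g\tau_1}.$$
Combine this with (2.4), (6.2) and Proposition 4.2, and take the supremum over $\psi(\tau_1)$. For $2\tau_a\le\tau_1\le\tau^*$ we get
$$\|w(\tau_1)-\mathsf m\zeta(\tau_1)\|_{H^{-6}}\lessapprox e^{g\tau_1}\Big(\lambda h^{1+c}+\sup_{[\tau_a,\tau_1]}e^{-g\tau}\varrho(\tau)\Big).\tag{6.8}$$

### 6.3. Step 3: the amplification stage

Let $\mathsf W=\sup_{[2\tau_a,\tau^*]}e^{-g\tau}\|w\|_{H^{-6}}$. We repeat the derivation of (6.4), now using $\|w\|\le\|w\|_{H^{-6}}^{1/7}\|w\|_{H^1}^{6/7}$. This gives
$$\varrho(\tau)\lessapprox\lambda^{1/3}+\sup_{[0,\tau]}\|w\|_{H^{-6}}^2\lessapprox\lambda^{1/3}+\delta^{1/2}\mathsf We^{g\tau},\tag{6.9}$$
where the times before $2\tau_a$ are covered by (6.5). Use (6.5) when $\lambda e^{g\tau}\le h^2$, and (6.9) otherwise. On $[\tau_a,\tau^*]$ we find
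$$e^{-g\tau}\varrho(\tau)\lessapprox\lambda h^2+\delta^{1/2}\mathsf W.$$

Assume the hypothesis of (ii). Since $h^c\le\delta\,\delta_{n+1}$, (6.8) gives $\mathsf W\lessapprox\lambda h\delta_{n+1}$. By (6.1) and Proposition 5.1, this means $\mathsf W\lessapprox\delta e^{-g\mathcal T}$. Then (6.9) gives $\varrho\lessapprox\delta^{3/2}$, so $\tau^*=\mathcal T$. Returning to (6.8), we get
$$\|w(\mathcal T)-\mathsf m\zeta(\mathcal T)\|_{H^{-6}}\lessapprox\delta^{3/2}.$$
The identity $\|v-B\|^2=\|Q\|^2+2\operatorname{Re}\langle w,Q\rangle+\|w\|^2$ now proves (ii). ∎

## 7. Non-uniqueness

We prove Theorem A′. We may assume $s\ge1$ and $\varepsilon\le1$. The indices are restored, and each formula involving $\zeta_{0,n}$ is written in the variables of level $n$.

*Step 1: the chain of packets.* Take $\log k_n=\Lambda^n$ for $n=n_0-1$ and $n=n_0$. Let $B_{n_0-1}$ be the classical solution with datum $\varphi$. It is a background of level $n_0$ when $n_0$ is large.

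Suppose that $k_n$ and a background $B_{n-1}$ of level $n$ have been constructed. Sections 3–5 provide $U_n=B_{n-1}+Q_n$, $\zeta_n$ and $G_n>0$. Define $k_{n+1}$ by (6.1). With $\ell_n=\log k_n-\Lambda^n$, Proposition 5.1 and the choice of $\mathcal T_n$ give
$$(\tfrac32+\Lambda^{-2})(\ell_{n+1}-\ell_n)=-\ell_n+n^4+O(n^3).$$
Thus (2.2) holds at $n+1$.

For $\mathfrak m\in[0,N_{n+1}^2]$, let $B_n$ be the classical solution with datum $U_n(0)-\lambda_n\mathfrak m\,\zeta_{0,n}$. By Gronwall's lemma it exists on $[0,t_{n+1}]$ and depends continuously on $\mathfrak m$. In the variables of level $n$ it satisfies
$$\|B_n-U_n\|_{H^6}\lessapprox\lambda_n.\tag{7.1}$$

We check that $B_n$ is a background of level $n+1$. In the original variables, for fixed $s'\in[0,\frac32)$ and $n_0\le i\le n$,
$$\|Q_i(0)\|_{H^{s'}}\le A_i^Ck_i^{s'/2-3/4},\qquad\|B_i(0)-U_i(0)\|_{H^{s'}}\le A_i^C\lambda_i.\tag{7.2}$$
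These bounds, (3.5) and (7.1) imply (B1). For (B2), write
$$B_n=B_{n_0-1}+\sum_{i=n_0}^n\big(Q_i+(B_i-U_i)\big).$$
Let $t\le t_{n+1}-k_n^{-1/5}$. Then $|\gamma_{n+1}(t)-\gamma_n(t)|\ge2k_n^{-1/5}$, and $|\gamma_{n+1}(t)-\gamma_i(t)|\ge t_{i+1}/2$ for $i<n$. In each case the distance exceeds $2k_i^{-1/4}$. By (4.5) and (7.1), the $i$-th term of the sum is at most $k_i^{-c}$ at $(0,\gamma_{n+1}(t))$. The first term tends to $b$ as $n_0\to\infty$. This proves (B2).

Let $Q_{n+1}$ be the packet on this background. Its final mass $\|Q_{n+1}(\mathcal T_{n+1})\|^2$, in the variables of level $n+1$, is a continuous function of $\mathfrak m$ with values in $[0,N_{n+1}^2]$. We choose a fixed point $\mathfrak m=\mathfrak m_{n+1}$ of this function. This completes the induction.

*Step 2: the data.* By (7.2), the smooth functions $U_j(0)$ converge in every $H^{s'}$, $s'<\frac32$, to a limit $u_0$. For large $n_0$ we have $\|u_0-\varphi\|_{H^s}<\varepsilon$. For $\theta\in[-1,1]$ set
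$$u^\theta_{0,j}=U_j(0)+\theta\lambda_j\delta_{j+1}\zeta_{0,j}.$$
These data belong to $H^\infty$ and converge to the same $u_0$ for every $\theta$.

*Step 3: transmission along the chain.* For a solution $u$, let $v$ be its expression in the variables of level $n$, and define
$$\theta_n(u)=\delta_n^{-1}\Big(\|v(\mathcal T_n)-B_{n-1}(\mathcal T_n)\|^2-\|Q_n(\mathcal T_n)\|^2\Big).$$
This is a function of $u(t_n)$, Lipschitz on bounded subsets of $L^2$.

Let $u$ be any admissible solution with datum $u^\theta_{0,j}$. At level $j$, Proposition 6.1 applies with $\tilde q=r=0$. Together with (6.1), it gives $|\theta_j(u)-\theta|\le\delta_j^{1/4}$.

At a level $n<j$, it applies with $\alpha=-\lambda_n\mathfrak m_{n+1}$ and $\tilde q=Q_{n+1}(0)$. Indeed, by (7.2), the remaining terms have $H^1$ norm at most $k_nk_{n+2}^{-1/5}\le\lambda_n^2$ in the variables of level $n$. By the choice of $\mathfrak m_{n+1}$,
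$$\|v(\tau_\times)-B_n(\tau_\times)\|^2=\lambda_n\big(\mathfrak m_{n+1}+\delta_{n+1}\theta_{n+1}(u)\big).$$
With (7.1) and Proposition 6.1 (i), this yields $\mathsf m=\lambda_n\delta_{n+1}\theta_{n+1}(u)+O(\lambda_n^{4/3})$. Proposition 6.1 (ii) and (6.1) then show that
$$|\theta_{n+1}(u)|\le2\quad\Longrightarrow\quad|\theta_n(u)-\theta_{n+1}(u)|\le\delta_n^{1/4}.$$
Let $\epsilon_n=\sum_{i\ge n}\delta_i^{1/4}$, so that $\epsilon_{n_0}\le1$ and $\epsilon_n\to0$. Descending induction gives
$$|\theta_n(u)-\theta|\le\epsilon_n\qquad(n_0\le n\le j),\tag{7.3}$$
whenever $u$ is defined on $[0,t_n]$.

*Step 4: conclusion.* If $\theta\ne\theta'$, then (7.3) proves (ii) at every time $t_n$ with $2\epsilon_n<|\theta-\theta'|$.

For (i), take $T$ from Lemma 2.2 for the ball of radius $\|\varphi\|_{H^1}+2$, and $n_0$ so large that $t_{n_0}\le T$. For each $\theta$, admissible solutions with data $u^\theta_{0,j}$ converge along a subsequence, in $\mathcal C^0([0,T],L^2)$, to an admissible solution $u^\theta$ with datum $u_0$. Inequality (7.3) passes to the limit, so $\theta_n(u^\theta)\to\theta$. Hence $u^\theta(t_n)\ne u^{\theta'}(t_n)$ for all large $n$ when $\theta\neq\theta'$. ∎

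## Appendix A

### A.1. Proof of Lemma 2.1

We first show that, uniformly over unit squares $\mathcal Q\subset\mathbb R^2$ and for $|\alpha|\le j$,
$$\int_{\mathbb R}\|X^\alpha e^{-itL_+}\Pi^\perp f\|_{L^2(\mathcal Q)}^2\,dt\lesssim\|f\|_{H^j}^2.\tag{A.1}$$
Majorize the indicator of the $y$-side of $\mathcal Q$ by a nonnegative Schwartz weight with Fourier support in $[-1,1]$. The pieces of $f$ with $\pm\eta\in[p,p+1]$, $p\in\mathbb N$, are almost orthogonal for this weight. It therefore suffices to treat one piece, uniformly in $y$.

Take first $\alpha=0$, and let $f_\ell(\eta)$ be the Hermite coefficients of the piece. On the range of $\Pi^\perp$, the eigenvalues of $L_+$ are $c_\ell|\eta|$, where $c_\ell$ runs through $2,4,6,\dots$. Change variables to $\rho=c_\ell|\eta|$ and write $\eta_\ell=\pm\rho/c_\ell$. By Plancherel's theorem in $t$ and the Cauchy–Schwarz inequality, the squared $L^2_t$ norm at $(x,y)$ is bounded by a constant times
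$$\int_0^\infty\Big(\sum_\ell\frac{|f_\ell(\eta_\ell)|^2}{c_\ell}\Big)\Big(\sum_{\ell:\ p\le|\eta_\ell|\le p+1}\frac{|\eta_\ell|^{1/2}\,\mathsf h_\ell(|\eta_\ell|^{1/2}x)^2}{c_\ell}\Big)d\rho.$$
We have $\|\mathsf h_\ell\|_{L^2}=1$ and $|\mathsf h_\ell|\le1$. The integral of the second factor over a unit interval in $x$ is therefore at most $\sum c_\ell^{-1}\min(1,|\eta_\ell|^{1/2})$. For $p\ge1$ this is bounded, because $c_\ell\in[\rho/(p+1),\rho/p]$. For $p=0$ it is at most $\rho^{1/2}\sum_{c_\ell\ge\rho}c_\ell^{-3/2}\lesssim1$. The first factor integrates to a constant times $\|f\|^2$.

The operator $X^\alpha$ replaces $\mathsf h_\ell$ by a combination of the $\mathsf h_{\ell+i}$, $|i|\le|\alpha|$, with coefficients $O\big(((2\ell+1)|\eta|)^{|\alpha|/2}\big)$. The same computation then proves (A.1).

Rescaling time gives the factor $h^{1/2}$, and Minkowski's inequality handles the source. Finally, since $H^4\subset H^2(\mathbb R^2)$, for $|\alpha|\le j$ we have
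$$\Big(\sum_{\mathcal Q}\sup_{I\times\mathcal Q}|X^\alpha W|^2\Big)^{1/2}\lesssim\|W\|_{L^\infty_IH^{j+4}}+\|\dot W\|_{L^1_IH^{j+4}},$$
where the squares tile the plane. The Leibniz rule completes the proof. ∎

### A.2. Proof of Lemma 2.2

Solutions of the truncated equations conserve their mass and energy. This bounds them in $H^1$ when $\kappa=1$. When $\kappa=-1$, it gives
$$\|u(t)\|_{H^1}^2\le\|u(0)\|_{H^1}^2+C\|u(t)\|_{L^4}^4.$$
As long as $\|u\|_{H^1}\le\rho$, the equation gives $\|u(t)-u(t')\|\le C_\rho|t-t'|^{1/2}$, and hence $\|u(t)-u(0)\|_{L^4}\le C_\rho t^{1/8}$. A continuity argument yields an $H^1$ bound on an interval $[0,T]$ that depends only on the size of the datum.

Consider a sequence of such solutions, bounded in $L^\infty H^1$, with $R\to\infty$ and with data converging in $H^1$. The embedding $H^1\subset L^2_{\rm loc}$ is compact. A subsequence therefore converges, for every $t$, weakly in $H^1$ and strongly in $L^2_{\rm loc}$. The limit solves (NLS-G) in $L^\infty H^1\cap W^{1,\infty}H^{-1}$, so it conserves mass. It follows that the convergence is strong in $L^2$, and uniform in $t$ by equicontinuity. By interpolation it also holds in $\mathcal C^0L^4$.

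Lower semicontinuity gives the energy inequality. Combined with weak continuity in $H^1$ and continuity in $L^4$, this gives strong $H^1$ continuity at $t=0$. The statement on sequences of admissible solutions follows by a diagonal argument. ∎
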